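\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\oW}{\overline W}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
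\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[SPECIAL GROUPS AND CALABI--YAU VARIETIES]{SPECIAL GROUPS AND BIRATIONAL AUTOMORPHISMS OF CALABI--YAU VARIETIES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every virtually compact special group is commensurable with the birational automorphism group of a Calabi--Yau variety with factorial terminal singularities. This applies to every lattice in $\PSL_2(\CC)$, and to both arithmetic and non-arithmetic cocompact lattices in $\SO(n,1)$ for every $n\geq3$.

We also describe these groups geometrically. The marked minimal models of our varieties are the vertices of a prescribed CAT(0) cube complex, suitably subdivided, and the flops are its edges. For irreducible infinite right-angled Coxeter groups we construct smooth complete-intersection models, on which the Coxeter generators act as deck involutions.
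\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mazur~\cite[Section~7]{Maz93} asked how closely the automorphism group of a projective variety must resemble an arithmetic group. For $K3$ surfaces the answer has two sides. Totaro~\cite{Tot12} found examples whose automorphism groups are commensurable with no arithmetic group. On the other hand, Hashimoto--Lee~\cite{HL} and Hashimoto--Oda~\cite{HO26} realized congruence subgroups of the modular group and of Bianchi groups as automorphism groups in Picard ranks three and four. These realizations rest on the N\'eron--Severi lattice, so they only produce subgroups of integral orthogonal groups of signature $(1,\rho-1)$ with $\rho\leq20$. They leave open which hyperbolic lattices can be the symmetry group of a Calabi--Yau variety at all.

In higher dimension the natural group is the birational automorphism group $\Bir(X)$. It equals $\Aut(X)$ for a $K3$ surface, and it is the group that appears in the movable cone conjecture of Morrison and Kawamata. Apart from groups derived from abelian and hyperk\"ahler varieties, few infinite groups are known to occur. Cantat--Oguiso~\cite{CO15} and Y\'a\~nez~\cite{Yan22} obtained free products of groups of order two. Hoff--Stenger--Y\'a\~nez~\cite{HSY22}, building on work of Wang~\cite{Wan22}, obtained free groups. Coxeter groups generated by flops of complete-intersection threefolds are studied in~\cite{AR26}.

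In this paper we show that, up to commensurability, all the compact special groups of Haglund and Wise occur. By a \emph{Calabi--Yau variety} we mean a normal complex projective variety $X$ with terminal singularities such that
\[
K_X\sim0,\qquad H^p(X,\cO_X)=0\quad\text{for }0<p<\dim X.
\]
A group is \emph{virtually compact special} if a subgroup of finite index is the fundamental group of a compact special cube complex; see Subsection~\ref{subsec:special}. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

\begin{introthm}[Theorems~\ref{thm:system}, \ref{thm:CY}, \ref{thm:bir}]\label{intro:main}
Every virtually compact special group is commensurable with $\Bir(X)$ for some factorial Calabi--Yau variety $X$.
\end{introthm}

Combined with the work of Agol, Wise and Bergeron--Haglund--Wise, this extends the realization of Bianchi groups to all finite-volume hyperbolic three-manifolds and to hyperbolic spaces of every dimension.

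\begin{introthm}\label{intro:lattices}
Each of the following groups is commensurable with the birational automorphism group of a factorial Calabi--Yau variety:
\begin{enumerate}
\item every lattice in $\PSL_2(\CC)$;
\item every cocompact arithmetic lattice of simplest type in $\SO(n,1)$, for every $n\geq2$;
\item the cocompact non-arithmetic lattices of Gromov and Piatetski-Shapiro in $\SO(n,1)$, for every $n\geq3$;
\item every right-angled Artin group, and every hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex.
\end{enumerate}
\end{introthm}

Thus neither arithmeticity nor a bound on the dimension of the hyperbolic space survives beyond surfaces. To our knowledge, it was not known that $\Bir(X)$ can be commensurable with a non-arithmetic lattice in $\SO(n,1)$, $n\geq 3$, or with any lattice in $\SO(n,1)$ for large $n$.

\medskip

Our next result shows that the cube complex itself is visible in the birational geometry. A \emph{marked minimal model} of $X$ is a birational map from $X$ to a $\mathbb Q$-factorial terminal projective variety with nef canonical class, up to isomorphism of the target.

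\begin{introthm}[Theorem~\ref{thm:bir} and Corollary~\ref{cor:cone}]\label{intro:geometry}
Let $Q$ be a connected compact special cube complex of positive dimension. There is a factorial Calabi--Yau variety $X$, with $\Bir(X)$ commensurable with $\pi_1(Q)$, such that the following hold.
\begin{enumerate}
\item The graph of marked minimal models and flops of $X$ is the one-skeleton of a cubical subdivision of the universal cover of $Q$.
\item Every minimal model has a simplicial nef cone and a finite automorphism group.
\item The group $\Bir(X)$ acts on the effective movable cone with a rational polyhedral fundamental domain.
\end{enumerate}
\end{introthm}

The construction starts from a known one. A general tensor with $k$ factors of equal dimension defines $k$ Calabi--Yau manifolds, one for each omitted factor, and any two of them differ by a determinantal flop~\cite{Wan22,HSY22}. This gives a free group. To obtain other groups we use many tensors, together with a device that allows one flop to forbid another. The device is the variety of flags $\CC^3\subset\CC^4\subset\CC^7$. Its incidence condition is linear in each of the two Pl\"ucker vectors when the other is fixed, so either vector can be flopped. Once one has been flopped, however, the other moves in a non-linear variety, and its wall of the nef cone becomes a fibration. In Section~\ref{sec:systems} we show that such pairwise exclusions suffice to encode a finite cover of any compact special cube complex.

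\medskip

The varieties obtained in this way are singular and of large dimension, and we do not know whether $X$ can always be chosen smooth in Theorem~\ref{intro:main}. For right-angled Coxeter groups there is a simpler construction, which is smooth.

\begin{introthm}[Theorem~\ref{thm:smooth}]\label{intro:smooth}
Let $W$ be an irreducible infinite right-angled Coxeter group. There is a smooth Calabi--Yau complete intersection $X_W$ in a product of projective spaces such that $W$ is a subgroup of finite index in $\Bir(X_W)$, generated by deck involutions.
\end{introthm}

In particular, non-arithmetic lattices already occur for Calabi--Yau manifolds; see Example~\ref{ex:polyhedra}.

\section{Preliminaries}

All varieties are defined over $\CC$. For a vector bundle $\cA$, we write $\PP(\cA)$ for the bundle of lines in $\cA$. A birational map is \emph{small} if it is an isomorphism in codimension one. A sheaf is \emph{acyclic} if all its cohomology groups vanish.

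We begin with standard facts on minimal models.

\begin{lemma}\label{lem:standard}
Let $X$ be a $\mathbb Q$-factorial Calabi--Yau variety of dimension at least two, and let $\varphi\colon X\dashrightarrow X'$ be a marked minimal model.
\begin{enumerate}
\item The map $\varphi$ is small.
\item If $\varphi_*$ takes a nef class to an ample class, then $\varphi$ is an isomorphism.
\item If $\Nef(X)$ is rational polyhedral, then $\Aut(X)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), see~\cite[Section~3.8]{KM98}. In (2), a small perturbation of the class is rational and ample on both varieties, so both are the Proj of the same section ring. In (3), the group $\Aut(X)$ fixes the sum of the primitive generators of $\Nef(X)$, which is ample. Hence it is a linear algebraic group. It is finite because $X$ is not uniruled.
\end{proof}

The next statement is the minimal model program with scaling for $(X,\varepsilon D)$.

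\begin{theorem}[{\cite[Corollary~1.4.2]{BCHM}}]\label{thm:mmp}
Let $D$ be a big $\mathbb R$-divisor on a $\mathbb Q$-factorial Calabi--Yau variety. There is a finite sequence of birational maps after which the transform of $D$ is nef. Each map is the divisorial contraction or the flop of an extremal ray on which the transform of $D$ is negative.
\end{theorem}

We shall recognize these steps as follows. Suppose that $\pi\colon X\to Z$ contracts exactly the curves of one extremal ray, and that $H$ is a $\pi$-ample Cartier divisor. If $\varphi\colon X\dashrightarrow X'$ is a small map over $Z$ and $-\varphi_*H$ is ample over $Z$, then
$X'=\operatorname{Proj}_Z\bigoplus_n\pi_*\cO(-nH)$. Hence the ray is small and $\varphi$ is its flop.

Our equations are sections of bundles that are not ample. We therefore need the following form of the Lefschetz theorem, which goes back to Sommese~\cite{Som78} and Goresky--MacPherson~\cite{GM88}.

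\begin{lemma}\label{lem:lefschetz}
Let $Y$ be a smooth connected projective variety of dimension $n$, and let $P=\PP(\cA)$ be a projective bundle over $Y$. Let $\psi\colon P\to\PP^N$ be a morphism that embeds each fiber $P_y$ linearly. Assume that
\[
\dim(P\times_{\PP^N}P)\leq2n-4.
\]
For a hyperplane $\Lambda$, put $Y_\Lambda=\{y\mid\psi(P_y)\subset\Lambda\}$. Then $H^k(Y,\ZZ)\to H^k(Y_\Lambda,\ZZ)$ is bijective for $k\leq2$.
\end{lemma}

\begin{proof}
The variety $U=P\setminus\psi^{-1}(\Lambda)$ is an affine-space bundle over $Y\setminus Y_\Lambda$, and it is proper over the affine variety $\PP^N\setminus\Lambda$. The sheaf $R^q\psi_*\ZZ$ is supported where the fibers have dimension at least $q/2$. This locus has dimension at most $2n-4-q$. Artin vanishing~\cite[Theorem~3.1.13]{Laz04} and the Leray spectral sequence give $H^k(U,\ZZ)=0$ for $k>2n-4$. By duality,
$H_k(Y,Y_\Lambda;\ZZ)\cong H^{2n-k}(Y\setminus Y_\Lambda,\ZZ)=0$ for $k\leq3$.
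\end{proof}

On $\Gr(3,7)$, let $U$ be the tautological subbundle and let $\cQ$ be the quotient bundle. Let $U^\perp=\cQ^*$ be the annihilator of $U$, and put $L=\bigwedge^3U^\perp\cong\cQ(-1)$. Thus $L$ has rank four, $\det L=\cO(-3)$ and $\bigwedge^3U=\cO(-1)$. The canonical bundle is $\cO(-7)$.

\begin{lemma}\label{lem:bott}
The following statements hold on $\Gr(3,7)$.
\begin{enumerate}
\item The bundles $(\bigwedge^bL)(-s)$, for $0\leq b\leq4$ and $1\leq s\leq3$, and $\cO(-4)$ are acyclic.
\item The bundles $(\Sym^uL^*)(s-3)$, for $u,s\geq0$, have no higher cohomology.
\end{enumerate}
\end{lemma}

\begin{proof}
To the Schur bundle $(\mathbb S^\alpha\cQ)(-n)$ attach the sequence
\[
(\alpha_1+6,\ \alpha_2+5,\ \alpha_3+4,\ \alpha_4+3,\ n+2,\ n+1,\ n).
\]
By Bott's theorem~\cite[Section~4.1]{Wey03}, the bundle is acyclic if an entry is repeated. It has no higher cohomology if the sequence is strictly decreasing.

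In (1) we have $\alpha=(1^b)$ and $n=b+s$. The first four entries form the set $\{3,\dots,7\}\setminus\{7-b\}$. If $2\leq n\leq6$, two of the last three entries lie in $\{3,\dots,7\}$, so there is a repetition. This includes $\cO(-4)$. If $n=1$, then $b=0$ and $3$ is repeated. If $n=7$, then $b=4$ and $7$ is repeated.

In (2) we have $\alpha=(u,u,u,0)$ and $n=3-s$. The sequence is strictly decreasing if $n\leq0$, and $3$ is repeated if $n\in\{1,2,3\}$.
\end{proof}

\section{Special groups and block systems}\label{sec:systems}

\subsection{Block systems}
We first introduce the combinatorial input of the construction. The complexes below are state complexes in the sense of Ghrist--Peterson~\cite{GP07}, with a very restricted kind of move.

\begin{definition}\label{def:system}
A \emph{block system} is a finite simple graph whose vertices, called \emph{slots}, are partitioned into \emph{blocks} $I_t$, $t\in\ZZ/r$, with $r\geq2$. We require the following.
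\begin{enumerate}
\item No edge joins two slots of the same block.
\item Each block $I_t$ consists of an \emph{anchor} $a_t$ and at least two \emph{ordinary} slots.
\item The neighbors of $a_t$ are exactly the ordinary slots of $I_{t+1}$.
\end{enumerate}
A \emph{state} is a set $S$ of pairwise non-adjacent ordinary slots, one from each block. A slot $j\notin S$ is \emph{free} at $S$ if it has no neighbor in $S$, and \emph{blocked} otherwise.
\end{definition}

Anchors are always blocked, so they play no combinatorial role. They are needed only in the geometry. If $j$ is free at $S$ and $h$ is the slot of $S$ in the same block, then
$S^j=(S\setminus\{h\})\cup\{j\}$ is a state at which $h$ is free.

\begin{definition}
The \emph{state complex} has the states as vertices, and an edge joining $S$ to $S^j$ for each free slot $j$. Whenever $j$ and $j'$ are non-adjacent free slots at $S$ in different blocks, the states $S,S^j,S^{j'},(S^j)^{j'}$ span a square. A connected component is \emph{simple} if, at each of its states, every block has at most one free slot.
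\end{definition}

\subsection{Special cube complexes}\label{subsec:special}
We call a compact nonpositively curved cube complex $Q$ \emph{special} if it has a combinatorial local isometry to the Salvetti complex of a right-angled Artin group. By~\cite[Proposition~3.10 and Theorem~4.2]{HW08}, this agrees with the other definitions up to finite covers.

\begin{theorem}\label{thm:system}
Let $Q$ be a connected compact special cube complex of positive dimension. There is a block system whose state complex has a simple component $\Sigma$ isomorphic to the two-skeleton of a cubical subdivision of a finite cover of $Q$. In particular, $\pi_1(\Sigma)$ has finite index in $\pi_1(Q)$.
\end{theorem}

The local isometry orients the edges of $Q$ and labels them by Artin generators. Replace $Q$ by its subdivision in which every edge is cut in half. Give the two halves of an edge with label $x$ the \emph{colors} $x^-$ and $x^+$, and use the same colors on parallel edges. Two colors \emph{commute} if their labels are distinct commuting generators. Then $Q$ has no loops, and it has the following properties.
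\begin{itemize}
\item Each vertex lies on at most one edge of each color.
\item A set of edges at a vertex spans a cube exactly when their colors commute pairwise.
\item Opposite edges of a square have the same color.
\end{itemize}

Let $\cC$ be the set of colors, and let $W$ be the right-angled Coxeter group on $\cC$ with these commutation relations. Write $\lk(s)$ for the set of colors other than $s$ that commute with $s$, and put $\st(s)=\lk(s)\cup\{s\}$.

For a vertex $v$, let $v\cdot s$ be the other endpoint of the edge of color $s$ at $v$. Put $v\cdot s=v$ if there is no such edge. This defines a right action of $W$, as in the canonical completion of~\cite{HW08}. Indeed, suppose that $s$ and $u$ commute. If both colors occur at $v$, then they span a square. If only $s$ occurs, then $u$ does not occur at $v\cdot s$ either, for otherwise the square at $v\cdot s$ would contain an edge of color $u$ at $v$. In all cases $(v\cdot s)\cdot u=(v\cdot u)\cdot s$.

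The next lemma uses the retractions of $W$, in the manner of~\cite{ABO}.

\begin{lemma}\label{lem:quotient}
The action factors through a finite quotient $\oW$ of $W$ with the following property. If $\oW_J$ is the subgroup generated by $J\subset\cC$, then
\[
\oW_J\cap\oW_K=\oW_{J\cap K},\qquad s\notin\oW_{\cC\setminus s}\quad(s\in\cC).
\]
\end{lemma}

\begin{proof}
Let $N_0$ be the intersection of $[W,W]$ with the kernel of the action. Let $r_J$ be the endomorphism of $W$ that fixes the generators in $J$ and kills the others. Put $N=\bigcap_Jr_J^{-1}(N_0)$ and $\oW=W/N$. The subgroup $N\subset N_0$ is normal and of finite index. Since $r_Kr_J=r_{J\cap K}$, every $r_J$ descends to $\oW$. An element of $\oW_J\cap\oW_K$ is fixed by $r_J$ and $r_K$, so it lies in $\oW_{J\cap K}$. The last assertion follows from the surjection $\oW\to(\ZZ/2)^{\cC}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
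Fix a vertex $v_0$. Reading colors along paths gives a homomorphism $\pi_1(Q,v_0)\to\oW$. Let $Q'$ be the corresponding connected finite cover. Its vertices are pairs $(v,w)$ with $w\in\oW$ and $v=v_0\cdot w$, so we identify them with elements $w$ of $\oW$.

Say that $s$ is \emph{open} at $w\in\oW$ if $v_0\cdot ws\neq v_0\cdot w$. At a vertex $w$ of $Q'$, this means that there is an edge of color $s$, and this edge ends at $ws$. Since $s$ is central in $\oW_{\st(s)}$, openness depends only on the coset $w\oW_{\st(s)}$. We call such a coset an \emph{$s$-wall} if $s$ is open on it. We call any coset $w\oW_{\cC\setminus s}$ an \emph{$s$-region}.

For each color $s$ we form two blocks. The ordinary slots of $R_s$ are the $s$-regions. The ordinary slots of $M_s$ are a second copy of the $s$-regions, together with the $s$-walls. We draw the following edges.
\begin{enumerate}
\item[(a)] A slot of $R_s$ is joined to a slot of $M_s$ if the two cosets are disjoint.
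\item[(b)] For $u\notin\st(s)$, each wall in $M_s$ is joined to every ordinary slot of $M_u$, except for the unique $u$-region that contains it.
\end{enumerate}
Finally, we order the blocks cyclically and add anchors.

Let $w$ be a vertex of $Q'$, and let $J$ be a set of pairwise commuting colors that are open at $w$. Define a state $S(w,J)$ as follows. In $R_s$ take the region $w\oW_{\cC\setminus s}$. In $M_s$ take the wall $w\oW_{\st(s)}$ if $s\in J$, and the region $w\oW_{\cC\setminus s}$ otherwise. This state determines $J$. By Lemma~\ref{lem:quotient} it also determines $w$, as the intersection of the chosen regions. We now list its free slots.

\emph{The block $R_s$.} If $s\notin J$, then (a) leaves no free slot. If $s\in J$, exactly two regions meet $w\oW_{\st(s)}$, namely $w\oW_{\cC\setminus s}$ and $ws\oW_{\cC\setminus s}$. The second is the only free slot, and it leads to $S(ws,J)$.

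\emph{The regions in $M_s$.} By (a), the only candidate is $w\oW_{\cC\setminus s}$. It belongs to the state if $s\notin J$. If $s\in J$, it is free and leads to $S(w,J\setminus s)$.

\emph{The walls in $M_s$.} Let $\omega$ be a free wall. By (a), it meets $w\oW_{\cC\setminus s}$. By (b), for every $u\notin\st(s)$ we have $u\notin J$ and $\omega\subset w\oW_{\cC\setminus u}$. Hence $\omega$ meets
\[
w\Bigl(\oW_{\cC\setminus s}\cap\bigcap_{u\notin\st(s)}\oW_{\cC\setminus u}\Bigr)=w\oW_{\lk(s)},
\]
and so $\omega=w\oW_{\st(s)}$. Thus there is a free wall exactly when $s\notin J$, the color $s$ is open at $w$, and $s$ commutes with every color in $J$. It leads to $S(w,J\cup s)$.

It follows that the states $S(w,J)$ are the vertices of a simple component $\Sigma$. Now cut every edge of $Q'$ into three equal parts. Identify $(w,J)$ with the vertex of this subdivision that is reached from $w$ by moving one third in each direction of $J$. The moves listed above are exactly the edges of the subdivision.

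Two edges at a vertex span a square of the subdivision exactly when their colors are distinct and commute. In that case no edge of type (a) or (b) joins the two free slots. If the colors are equal, the free slots are distinct regions in $R_s$ and $M_s$, which are adjacent by (a). If the colors are distinct and do not commute, both free slots are walls, which are adjacent by (b). Hence the squares of the two complexes also agree.
\end{proof}

\section{Calabi--Yau varieties attached to states}

In this section and the next, we fix a block system. Let $\delta$ be the largest valence of a slot, and put $m=6\delta+5$.

\subsection{The construction}
For each edge $e=\{i,j\}$, choose a pair of mutually dual seven-dimensional vector spaces $E_{i,e}$ and $E_{j,e}$. For each slot $i$, put
\[
V_i=V_i^0\oplus\bigoplus_{e\ni i}{\textstyle\bigwedge^3}E_{i,e},
\qquad \dim V_i^0=m-4\deg(i)\geq5.
\]
We write $y_{i,e}$ for the component of $y_i\in V_i$ in $\bigwedge^3E_{i,e}$. For each block, choose a general tensor
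\[
T_t\in\bigotimes_{i\in I_t}V_i^*.
\]
The same tensors will be used for all states.

\begin{construction}\label{con:X}
Let $S=\{h_t\}_t$ be a state, with $h_t\in I_t$. Orient the edges so that no edge has its head in $S$. This is possible because no two slots of $S$ are adjacent. Let $n_i$ be the number of edges with head $i$.

For an edge $e$ with head $i$, put $G_e=\Gr(3,E_{i,e})$. Let $U_e$, $L_e$ and $g_e$ be the bundles $U$, $L$ and the Pl\"ucker class on $G_e$. If $j$ is the tail of $e$, then $L_e$ is a subbundle of $\bigwedge^3E_{j,e}\otimes\cO$. On $\prod_eG_e$ we therefore have subbundles
\[
\cA_i=(V_i^0\otimes\cO)\oplus\bigoplus_{\operatorname{head}(e)=i}{\textstyle\bigwedge^3}U_e\oplus\bigoplus_{\operatorname{tail}(e)=i}L_e\ \subset\ V_i\otimes\cO
\]
of rank $m-3n_i$. In particular, $\cA_{h_t}$ has rank $m$.

Let $B$ be the fiber product of the bundles $\PP(\cA_i)$, $i\notin S$, over $\prod_eG_e$. We write its points as $((U_e),(y_i))$. It has a morphism
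\[
\sigma\colon B\longrightarrow P_S:=\prod_{i\notin S}\PP(V_i).
\]
Let $H_i$ be the hyperplane class of $\PP(V_i)$. Restricting the tensors gives a section of
\[
\cE=\bigoplus_t\cA_{h_t}^*\otimes N_t,\qquad N_t=\cO\Bigl(\sum_{i\in I_t\setminus h_t}H_i\Bigr).
\]
Let $Y_S\subset B$ be its zero locus. Thus $Y_S$ is defined by the conditions that the linear forms $T_t(\,\cdot\,,(y_i)_{i\in I_t\setminus h_t})$ vanish on $\cA_{h_t}$. Let $X_S$ be the normalization of $\sigma(Y_S)$.
\end{construction}

The sections arising from tensors generate $\cE$. Hence $Y_S$ is smooth of the expected dimension, and it meets any fixed subvariety of $B$ properly. There are finitely many states and orientations, so we may impose such conditions for all of them at once.

\begin{theorem}\label{thm:CY}
The variety $X_S$ is a factorial Calabi--Yau variety, and it does not depend on the orientation. The group $\Cl(X_S)$ is generated by the classes $H_i$, $i\notin S$.
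\end{theorem}

We divide the proof into three lemmas.

\begin{lemma}\label{lem:picard}
The variety $Y_S$ is nonempty and connected, and $\Pic(B)\to\Pic(Y_S)$ is an isomorphism.
\end{lemma}

\begin{proof}
Impose the equations one block at a time, in any order. Let $Y$ be the smooth variety obtained before imposing those of $I_t$, and put $n=\dim Y$. By induction $Y$ is connected. The equations of the other blocks do not involve any $y_i$ with $i\in I_t$. Hence $Y$ is the fiber product of the $\PP(\cA_i)$, $i\in I_t\setminus h_t$, over a variety $Z$. There are at least two such slots, so
\[
\dim Z\leq n-2(m-3\delta-1).
\]
Let $P=\PP(\cA_{h_t}|_Y)$, and let $\psi$ be the map $P\to\prod_{i\in I_t}\PP(V_i)$ followed by the Segre embedding. Every fiber of $\psi$ injects into $Z$. Therefore the fiber product of $\psi$ with itself has dimension at most
\[
(n+m-1)+n-2(m-3\delta-1)=2n-4.
\]
We may thus apply Lemma~\ref{lem:lefschetz} to the hyperplane defined by $T_t$.

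We conclude that $H^k(B,\ZZ)\cong H^k(Y_S,\ZZ)$ for $k\leq2$. In particular, $H^1(Y_S,\ZZ)=0$, so $\Pic(Y_S)$ injects into $H^2(Y_S,\ZZ)$. Since $\Pic(B)=H^2(B,\ZZ)$, the claim follows.
\end{proof}

For an edge $e$ with head $i$, let $D_e\subset B$ be the divisor $\{y_{i,e}=0\}$. It is the zero locus of the map $\cO(-H_i)\to\bigwedge^3U_e$, so
\begin{equation}\label{eq:De}
D_e\sim H_i-g_e.
\end{equation}
Put $D=\sum_eD_e$.

\begin{lemma}\label{lem:canonical}
We have $K_B+c_1(\cE)\sim3D$. The morphism $Y_S\to X_S$ is birational, and its exceptional locus is $Y_S\cap D$.
\end{lemma}

\begin{proof}
We have
\begin{align*}
K_B&=-7\sum_eg_e-\sum_{i\notin S}\bigl((m-3n_i)H_i+c_1(\cA_i)\bigr),\\
c_1(\cE)&=m\sum_{i\notin S}H_i-\sum_{h\in S}c_1(\cA_h).
\end{align*}
Each edge contributes $g_e$ to $-\sum_ic_1(\cA_i)$ through its head and $3g_e$ through its tail. Hence the sum of the two classes is $3\sum_{i\notin S}n_iH_i-3\sum_eg_e\sim3D$.

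Outside $D$, the plane $U_e$ is recovered from the nonzero trivector $y_{\operatorname{head}(e),e}$. So $\sigma$ embeds $B\setminus D$, which is the full preimage of an open subset of $P_S$.

Now take a point of $Y_S\cap D_e$, and vary $U_e$ while fixing all other coordinates. The head of $e$ imposes no condition. Let $j$ be the tail. If $j\notin S$, the only condition is $y_{j,e}\in\bigwedge^3U_e^\perp$. It is satisfied by all three-planes in some four-dimensional space. If $j\in S$, then $U_e$ is subject to four equations on the twelve-dimensional variety $G_e$. In both cases the point lies on a curve in $Y_S$ contracted by $\sigma$.
\end{proof}

\begin{lemma}\label{lem:vanishing}
For a suitable orientation, $H^p(Y_S,\cO)=0$ for $0<p<\dim Y_S$.
\end{lemma}

\begin{proof}
The anchor $a_t$ has exactly one neighbor in $S$, namely $h_{t+1}$. Let $e_t$ be the edge joining them. Choose the orientation so that $e_t$ is the only edge with head $a_t$.

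The terms of the Koszul resolution of $\cO_{Y_S}$ are direct sums of the bundles
\[
\mathcal K_{\mathbf k}=\bigotimes_t{\textstyle\bigwedge^{k_t}}\bigl(\cA_{h_t}\otimes N_t^{-1}\bigr),\qquad0\leq k_t\leq m.
\]
Fix $t$ with $k_t>0$, and consider the projection of $B$ that forgets $y_{a_t}$ and $U_{e_t}$. Each fiber is the bundle $F=\PP(\cO^{m-4}\oplus\cO(-1))$ over $G_{e_t}$. The restriction of $\mathcal K_{\mathbf k}$ to $F$ is a direct sum of bundles
\[
{\textstyle\bigwedge^b}L_{e_t}\otimes\cO(-k_tH_{a_t}),
\]
and $b=0$ if $k_{t+1}=0$.

The direct images of $\cO(-k_tH_{a_t})$ on $G_{e_t}$ vanish if $k_t<m-3$. Otherwise only the top direct image is nonzero, and it is
\[
\Sym^{k_t-m+3}\bigl(\cO^{m-4}\oplus\cO(-1)\bigr)\otimes\cO(-1).
\]
This is a sum of line bundles $\cO(-s)$ with $1\leq s\leq k_t-m+4$. By Lemma~\ref{lem:bott}(1), the bundle $\mathcal K_{\mathbf k}$ is therefore acyclic if $0<k_t<m$. It is also acyclic if $k_t=m$ and $k_{t+1}=0$. Since the blocks are ordered cyclically, the only terms that remain are $\cO_B$ and $\det\cE^*$.

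The first has no higher cohomology. By Serre duality and Lemma~\ref{lem:canonical}, the group $H^q(B,\det\cE^*)$ is dual to $H^{\dim B-q}(B,\cO(3D))$. The bundle $\cO(3D)$ has no higher direct images on $\prod_eG_e$, and its direct image is
\[
\bigotimes_{i\notin S}\Sym^{3n_i}\cA_i^*\otimes\cO\Bigl(-3\sum_eg_e\Bigr).
\]
This is a sum of external products of the bundles in Lemma~\ref{lem:bott}(2). Hence $\det\cE^*$ has cohomology only in degree $\dim B$. The Koszul spectral sequence now gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
Consider the open subset of $B$ on which all the components $y_{i,e}$, $i\notin S$, are nonzero. It embeds in $P_S$. Its image consists of the points for which these components are nonzero and decomposable, and for which the two three-planes attached to any edge disjoint from $S$ annihilate each other. Neither this description nor the equations of $Y_S$ depend on the orientation. The subset meets $Y_S$ in a dense open set, so $X_S$ does not depend on the orientation either.

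By Lemma~\ref{lem:picard} and~\eqref{eq:De}, the group $\Pic(Y_S)$ is generated by the $H_i$ and the $D_e$. The latter are exceptional. Hence $\Cl(X_S)$ is generated by the Cartier classes $H_i$, and $X_S$ is factorial.

By adjunction, $Y_S$ has a top-degree form with divisor $3D|_{Y_S}$. It follows that $K_{X_S}\sim0$, and that every exceptional divisor of the resolution $Y_S\to X_S$ has positive discrepancy. So $X_S$ is terminal. Terminal singularities are rational, and Lemma~\ref{lem:vanishing} completes the proof.
\end{proof}

\section{Flops and birational automorphism groups}

\subsection{Walls of the nef cone}
For $j\notin S$, let $\pi_j$ be the projection from $X_S$ to $\prod_{i\notin S\cup\{j\}}\PP(V_i)$. Since $X_S\to P_S$ is finite, $H_j$ is $\pi_j$-ample. We show that $\pi_j$ gives a flop when $j$ is free, and a fibration when $j$ is blocked.

\begin{lemma}\label{lem:free}
Let $j\in I_t$ be free at $S$, and put $h=h_t$. There is a small birational map
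$\varphi_{S,j}\colon X_S\dashrightarrow X_{S^j}$, with inverse $\varphi_{S^j,h}$, such that the following hold.
\begin{enumerate}
\item It preserves the coordinates $y_i$ with $i\notin S\cup\{j\}$. The new coordinate $y_h$ is a rational function of those $y_i$ for which $i\in I_t\setminus\{h,j\}$ or $i$ is adjacent to $h$ or $j$.
\item It takes $H_i$ to $H_i$ for $i\neq j$, and it takes $H_j$ to
\[
-H_h+\sum_{i\notin S\cup\{j\}}b_iH_i,\qquad b_i\geq0.
\]
\end{enumerate}
Moreover, $\pi_j$ contracts a curve.
\end{lemma}

\begin{proof}
No two slots of $S\cup\{j\}$ are adjacent. Choose an orientation with no head in this set, and use it for both $S$ and $S^j$. Let $B_0$ be the fiber product of the $\PP(\cA_i)$ with $i\notin S\cup\{j\}$. The equations of the blocks other than $I_t$ define a smooth subvariety $Z\subset B_0$. It is connected by the proof of Lemma~\ref{lem:picard}.

On $Z$, the tensor $T_t$ defines a map between bundles of rank $m$,
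\[
M\colon\cA_j\longrightarrow\cA_h^*\otimes N,\qquad N=\cO\Bigl(\sum_{i\in I_t\setminus\{h,j\}}H_i\Bigr).
\]
By construction,
\[
Y_S=\{My_j=0\}\subset\PP(\cA_j|_Z),\qquad
Y_{S^j}=\{M^{\mathsf T}y_h=0\}\subset\PP(\cA_h|_Z).
\]
The map $M$ is a general member of a space of sections that generates the bundle of homomorphisms. So the locus where it has corank $c$ has codimension $c^2$ or is empty. For $c\geq2$, its preimage in either variety has codimension $c^2-c\geq2$. Over the locus of corank one, both varieties map isomorphically. We obtain a small map $Y_S\dashrightarrow Y_{S^j}$, which replaces the kernel of $M$ by the kernel of its transpose. The divisors $D_e$ are pulled back from $Z$, so the induced map $\varphi_{S,j}$ is also small.

At a general point, $\cA_h$ and $\cA_j$ are determined by the coordinates at the neighbors of $h$ and $j$. This proves (1).

On the locus of corank one, the adjugate of $M$ is a nowhere vanishing section of
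\[
\cO(-H_j-H_h)\otimes\det\cA_j^*\otimes\det\cA_h^*\otimes N^{m-1}.
\]
Hence $H_j+H_h\sim(m-1)c_1(N)+3\sum g_e$ there, where the sum is over the edges at $h$ or $j$. By~\eqref{eq:De}, the class $g_e$ becomes $H_{\operatorname{head}(e)}$ on $X_S$ and $X_{S^j}$. This proves (2).

Finally, the equations of $Z$ do not involve $y_{a_t}$. So we may fix all other coordinates of a point of $Z$ and let $y_{a_t}$ run through $\PP(V_{a_t}^0)$. On this projective space, of dimension at least four, $M$ is a square matrix of linear forms. Matrices of corank at least two form a closed cone of codimension four, so $M$ has corank at least two at some point. A line in its kernel gives a curve contracted by $\pi_j$.
\end{proof}

\begin{lemma}\label{lem:blocked}
If $j$ is blocked at $S$, then a general point of $X_S$ lies on a curve contracted by $\pi_j$.
\end{lemma}

\begin{proof}
Let $b\geq1$ be the number of edges joining $j$ to $S$. Choose the orientation so that these are the only edges with head $j$. Consider the projection of $B$ that forgets $y_j$ and the planes $U_e$ of these $b$ edges. Its fibers have dimension
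\[
12b+(m-3b-1)=m+9b-1.
\]
The forgotten coordinates occur only in the $m$ equations of the block containing $j$, and in the four equations coming from each of the $b$ summands $L_e$. Hence every component of a nonempty fiber of $Y_S$ has dimension at least
\[
(m+9b-1)-(m+4b)=5b-1>0.
\]
A curve in such a fiber through a point outside $D$ is not contracted by $\sigma$. Its image in $X_S$ is contracted by $\pi_j$.
\end{proof}

\begin{corollary}\label{cor:nef}
The classes $H_i$, $i\notin S$, form a basis of $\Pic(X_S)$ and generate $\Nef(X_S)$. Let $\Delta=\sum c_iH_i$ be a real class.
\begin{enumerate}
\item If $\Delta$ is big and $j$ is blocked, then $c_j>0$.
\item If $j$ is free, then $\varphi_{S,j}$ is the flop at the facet $\{c_j=0\}$. The coefficients of the transform of $\Delta$ are
\[
c'_h=-c_j,\qquad c'_i=c_i+b_ic_j\quad(i\notin S\cup\{j\}).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
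The classes $H_i$ are nef. For every $j\notin S$, the two lemmas give a curve $C_j$ with $H_j\cdot C_j>0$ and $H_i\cdot C_j=0$ for $i\neq j$. Together with Theorem~\ref{thm:CY}, this proves the first assertion. If $j$ is blocked, then $C_j$ can be taken through a general point. So it meets every big class positively, which gives (1). Part (2) follows from Lemma~\ref{lem:free} and the remark after Theorem~\ref{thm:mmp}.
\end{proof}

\subsection{The birational automorphism group}
Let $\Sigma$ be a simple component of the state complex. Fix a state $S_0$ of $\Sigma$, and put $X=X_{S_0}$. An edge path $\gamma$ from $S_0$ to $S$ determines a composite of flops
$\varphi_\gamma\colon X\dashrightarrow X_S$.

\begin{theorem}\label{thm:bir}
The assignment $\gamma\mapsto\varphi_\gamma$ identifies the vertices of the universal cover of $\Sigma$ with the marked minimal models of $X$, and its edges with the flops. It embeds $\pi_1(\Sigma,S_0)$ in $\Bir(X)$ as a subgroup of finite index.
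\end{theorem}

We first determine the relations among the flops.

\begin{lemma}\label{lem:homotopy}
The map $\varphi_\gamma$ depends only on the homotopy class of $\gamma$ relative to its endpoints.
\end{lemma}

\begin{proof}
Traversing an edge in the opposite direction gives the inverse map, so it suffices to consider a square. Suppose that its two moves replace $h$ by $j$ and $h'$ by $j'$. They take place in different blocks. Since all four corners are states, neither $h$ nor $j$ is adjacent to $h'$ or $j'$. By Lemma~\ref{lem:free}(1), the formula for $y_h$ involves neither $y_{h'}$ nor $y_{j'}$, and likewise with the two moves exchanged. So the two composites agree.
\end{proof}

The following lemma is an analogue of the positivity of roots in a Coxeter group.

\begin{lemma}\label{lem:positive}
If $\gamma$ is not homotopic to the constant path, then $\varphi_\gamma$ takes every ample class on $X$ to a class that is not nef.
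\end{lemma}

\begin{proof}
Choose $\gamma$ of minimal length $n\geq1$ in its homotopy class. Let $S_0,\dots,S_n$ be its states, with $S_k=S_{k-1}^{j_k}$. Let $c_i(k)$ be the coefficient of $H_i$ in the transform of a fixed ample class on $X_{S_k}$. All these transforms are big. We prove by induction on $k$ that
\begin{equation}\label{eq:positive}
c_{j_k}(k-1)>0.
\end{equation}

Put $j=j_k$. Let $l$ be the smallest index such that $j$ belongs to none of $S_l,\dots,S_{k-1}$. By the induction hypothesis and Corollary~\ref{cor:nef}(2),
\[
c_j(l)\leq c_j(l+1)\leq\dots\leq c_j(k-1).
\]
If $l=0$, the first term is positive by ampleness. If $j$ is blocked at one of these states, the corresponding term is positive by Corollary~\ref{cor:nef}(1). In both cases~\eqref{eq:positive} follows.

In the remaining case, $j\in S_{l-1}$ and $j$ is free at each of $S_l,\dots,S_{k-1}$. Let $l<p<k$. Then $j$ and $j_p$ are distinct free slots at $S_{p-1}$. They lie in different blocks because $\Sigma$ is simple. They are not adjacent because $j$ is free at $S_p$. So they span a square. Using these squares, we can move the $k$-th step back until it directly follows the $l$-th step, which it then cancels. This contradicts the minimality of $\gamma$, and proves~\eqref{eq:positive}.

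By Corollary~\ref{cor:nef}(2), the class on $X_{S_n}$ has $-c_{j_n}(n-1)<0$ as one of its coefficients. Hence it is not nef.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bir}]
By Lemma~\ref{lem:homotopy}, each vertex of the universal cover gives a marked minimal model. Lemma~\ref{lem:positive}, applied with any state as base point, shows that distinct vertices give distinct models. In particular, $\pi_1(\Sigma,S_0)$ embeds in $\Bir(X)$.

Let $\Delta$ be a big class on $X$, and apply Theorem~\ref{thm:mmp}. By Corollary~\ref{cor:nef}, an extremal ray on which a big class is negative belongs to a free slot. So every step is one of the maps $\varphi_{S,j}$. Hence
\begin{equation}\label{eq:cover}
(\varphi_\gamma)_*\Delta\text{ is nef for some path }\gamma.
\end{equation}
Let $f\colon X\dashrightarrow X'$ be a marked minimal model, and take for $\Delta$ the pullback of an ample class. By Lemma~\ref{lem:standard}, we have $f=u\circ\varphi_\gamma$ for an isomorphism $u\colon X_S\to X'$. Thus every marked minimal model comes from a vertex. The flops of $X_S$ correspond to the free slots, and hence to the edges.

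Now take $X'=X$. There are finitely many states $S$. For each of them there are finitely many isomorphisms $X_S\to X$, by Lemma~\ref{lem:standard}(3). Two paths from $S_0$ to $S$ differ by a loop. Therefore $\Bir(X)$ is a finite union of cosets of $\pi_1(\Sigma,S_0)$.
\end{proof}

\begin{corollary}\label{cor:cone}
The group $\Bir(X)$ acts on the effective movable cone of $X$ with a rational polyhedral fundamental domain.
\end{corollary}

\begin{proof}
Let $C$ be the big cone, and let $C_+$ be the convex hull of the rational points of $\overline C$. Choose one path from $S_0$ to each state, and let $\Pi$ be the convex hull of the pullbacks of the corresponding nef cones. It is rational polyhedral and is generated by movable divisors. By~\eqref{eq:cover}, its translates cover $C$.

By~\cite[Proposition~4.1 and Application~4.14]{Loo14}, the translates of $\Pi$ then cover $C_+$, and the action on $C_+$ has a rational polyhedral fundamental domain. It follows that $C_+$ is contained in the effective movable cone. The reverse inclusion holds because the effective cone is generated by rational points of $\overline C$.
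\end{proof}

\begin{proof}[Proof of Theorems~\ref{intro:main} and~\ref{intro:geometry}]
Apply Theorems~\ref{thm:CY} and~\ref{thm:bir} to the block system of Theorem~\ref{thm:system}. For a finite group, take $Q$ to be an interval. The remaining assertions are Corollaries~\ref{cor:nef} and~\ref{cor:cone} and Lemma~\ref{lem:standard}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:lattices}]
It suffices to know that the listed groups are virtually compact special. For (1), this is due to Agol~\cite{Ago13} in the cocompact case and to Wise~\cite{Wis21} otherwise. For (2), see~\cite{BHW11}.

The groups in (3) are virtually obtained by gluing quasiconvex subgroups of groups as in (2) along quasiconvex subgroups~\cite{GPS88}. They are hyperbolic, so the quasiconvex hierarchy theorem~\cite[Theorem~13.3]{Wis21} applies; see also~\cite{BHW11}. In (4), right-angled Artin groups are compact special by definition, and the hyperbolic case is~\cite[Theorem~1.1]{Ago13}.
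\end{proof}

\section{Complete-intersection models}

We turn to the smooth examples. The argument follows the pattern of Cantat--Oguiso~\cite{CO15}. The difference is that each equation involves at most two factors, which makes some of the involutions commute.

\begin{definition}
Let $W$ be an irreducible infinite right-angled Coxeter group. Its diagram has the generators as vertices, and $i\sim j$ if they do not commute. It is connected and has at least two vertices. Let $v_i$ be the valence of $i$, and choose a smooth quadric $F_i\subset\PP^{4v_i+1}$, with hyperplane class $H_i$. We define
\[
X_W\subset\prod_iF_i
\]
by imposing four general bilinear equations in $(x_i,x_j)$ for each edge $\{i,j\}$.
\end{definition}

\begin{theorem}\label{thm:smooth}
The variety $X_W$ is a Calabi--Yau manifold, whose dimension is four times the number of edges. The projection that forgets $x_i$ is generically of degree two onto its image. The deck involutions $\iota_i$ generate a subgroup of finite index in $\Bir(X_W)$ that is isomorphic to $W$.
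\end{theorem}

\begin{proof}
\emph{The Calabi--Yau property.}
Smoothness follows from Bertini's theorem. Since $K_{F_i}=-4v_iH_i$, adjunction gives $K_{X_W}\sim0$.

Let $Y$ be defined by any subset of the bilinear equations. For a nonempty set $J$ of vertices, let $e(J)$ be the number of edges inside $J$. Consider the pairs $(x,x')$ such that $x_i=x_i'$ exactly when $i\in J$. They have codimension $4\sum_{i\in J}v_i$ in $(\prod F_i)^2$. An equation imposes two independent conditions on such a pair, unless its edge lies inside $J$, in which case it imposes one. So these pairs have codimension at least
\[
4\sum_{i\in J}v_i-4e(J)\geq4
\]
in $Y\times Y$. Hence $\dim(Y\times_{F_i}Y)\leq2\dim Y-4$ for every $i$.

By Lemma~\ref{lem:lefschetz} and induction, every such $Y$ is connected, and the $H_i$ form a basis of its Picard group. The same estimate shows that the image of $Y$ in each $F_i$ has dimension at least four.

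The line bundle $\cO_{F_i}(-k)$ is acyclic for $0<k<4v_i$. So a summand of the Koszul resolution of $\cO_{X_W}$ is acyclic unless, for every $i$, it involves either all or none of the equations at $i$. Since the diagram is connected, only the first and last terms remain. Hence $H^p(X_W,\cO)=0$ for $0<p<\dim X_W$.

\emph{The involutions.}
Let $Z_i\subset\prod_{j\neq i}F_j$ be defined by the equations that do not involve $x_i$, and let $\pi_i\colon X_W\to Z_i$ be the projection. Each fiber is the intersection of $F_i$ with $4v_i$ hyperplanes, so $\pi_i$ is generically of degree two.

These hyperplanes form a general section of a globally generated bundle on $Z_i$. Their rank drops by $c$ in codimension $c(c+2)$. For each $c\geq0$, the further condition that their intersection lies in $F_i$ has codimension at least $\binom{c+3}{2}$. Thus the fibers of dimension $k\geq1$ occur in codimension at least $k+2$, and $\pi_i$ contracts no divisor.

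Together with one fixed hyperplane, the $4v_i$ hyperplanes meet in a point whose coordinates are sections of $4\sum_{j\sim i}H_j$. The divisor $\pi_{i*}H_i$ is the locus where this point lies on $F_i$. Consequently
\begin{equation}\label{eq:reflection}
\iota_i^*H_i=-H_i+8\sum_{j\sim i}H_j,\qquad\iota_i^*H_j=H_j\quad(j\neq i).
\end{equation}

We claim that $\pi_i$ contracts a curve. Otherwise the hyperplanes are independent everywhere. They then define a bundle of rank two on $Z_i$ with total Chern class $\prod_{j\sim i}(1+H_j)^{-4}$. The degree-three part of this class is the negative of a positive combination of cubic monomials in nef classes. It is nonzero, because the image of $Z_i$ in $F_j$ has dimension at least four. This is impossible in rank two.

It follows that the $H_i$ generate $\Nef(X_W)$. By~\eqref{eq:reflection}, the involution $\iota_i$ is the flop at the $i$-th facet.

\emph{The group.}
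The involution $\iota_i$ changes only $x_i$, by a formula in $x_i$ and the neighboring coordinates. So $\iota_i$ and $\iota_j$ commute when $i$ and $j$ are not adjacent. We obtain a homomorphism $W\to\Bir(X_W)$. It is injective, because~\eqref{eq:reflection} is a Tits--Vinberg representation of $W$, which is faithful~\cite[Theorem~2]{Vin71}. As in the proof of Theorem~\ref{thm:bir}, Theorem~\ref{thm:mmp} and Lemma~\ref{lem:standard} give $\Bir(X_W)=\Aut(X_W)\cdot W$, with $\Aut(X_W)$ finite.
\end{proof}

\begin{example}\label{ex:polyhedra}
Theorem~\ref{thm:smooth} applies to the reflection group of any right-angled hyperbolic polytope of finite volume and dimension at least two. For the regular ideal octahedron, the even subgroup is the level-two Gaussian Bianchi group that is realized on a $K3$ surface in~\cite{HO26}. The right-angled $120$-cell gives a cocompact lattice in $\operatorname{Isom}(\mathbb H^4)$. The L\"obell polyhedra give cocompact lattices in $\operatorname{Isom}(\mathbb H^3)$, all but finitely many of which are non-arithmetic~\cite{AMR09}.
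\end{example}

\end{document}
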